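\documentclass[11pt,a4paper]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\begin{center}
{\Large\textbf{The least discrepancy of rational lattices\\[1mm] in dimension three and higher}}

\vspace{8mm}

{\footnotesize \textbf{Keywords:} good lattice points, symmetrization, star discrepancy,\\ Zaremba index, entropy, Furstenberg set}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{4mm}

\begin{abstract}
In the plane, rational lattices attain the optimal order of the $L^2$ discrepancy. We show that in every dimension $d\ge 3$ this fails for almost all $N$: every rational lattice with $N$ points, symmetrized or not, has $L^2$ discrepancy $\gg (\log N)^{d-3/2}$, whereas Roth's exponent is $(d-1)/2$. For the same $N$, every lattice has star discrepancy $\gg(\log N)^{d-1}$, so Bykovskii's upper bound for good lattice points is sharp up to the factor $\log\log N$, and every lattice has Zaremba index $\ll N/(\log N)^{d-2}$. Only $O(X^{\varepsilon})$ lattices with at most $X$ points are exceptions.
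\end{abstract}

\section{Introduction}

The discrepancy function of a finite multiset $S\subset[0,1)^d$ is
\[ D(S,x)=\left|S\cap\big([0,x_1)\times\dots\times[0,x_d)\big)\right|-|S|x_1\cdots x_d , \]
and its norm in $L^p([0,1]^d)$ is denoted by $D_p(S)$. Roth \cite{RO1} proved that $D_2(S)\gg(\log|S|)^{(d-1)/2}$. There are point sets of this order in every dimension, both for $p=2$ \cite{RO2} and for all finite $p$ \cite{CH}.

By a \emph{lattice point set} we mean a set $P=L\cap[0,1)^d$, where $L\supseteq\Z^d$ is a lattice. The standard examples are the sets of Korobov and Hlawka,
\[ \left\{\left(\left\{\frac{nz_1}{N}\right\},\dots,\left\{\frac{nz_d}{N}\right\}\right)\,:\,0\le n\le N-1\right\},\qquad \gcd(z_1,\dots,z_d,N)=1; \]
see \cite[Chapter 5]{NI} for background. A \emph{symmetrization} of $P$ is a multiset
\[ S=\left\{(\{\sigma_1x_1\},\dots,\{\sigma_dx_d\})\,:\,x\in P,\ \sigma\in\Sigma\right\}, \]
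where $\Sigma\subseteq\{\pm1\}^d$ contains $(1,\dots,1)$. In particular, $P$ counts as a symmetrization of itself.

The first point sets of optimal $L^2$ discrepancy were Davenport's symmetrized lattices in the plane \cite{DA}. Borda \cite{BO} determined all optimal lattices in the plane. In the rational case, the symmetrized lattice belonging to $[0;a_1,\dots,a_r]$ is optimal precisely when the mean of the squares $a_k^2$ is bounded. Davenport already noticed that his construction would need a counterexample to Littlewood's conjecture to work in dimension $3$. This leaves the question of how good the best lattice with $N$ points is when $d\ge3$.

Our main result shows that for almost all $N$, even the best lattice is far from optimal. Note that there are $\asymp X^d$ lattice point sets with at most $X$ points.

\begin{thm}\label{maintheorem} Let $d\ge3$ and $\varepsilon>0$. There exists $c=c(d,\varepsilon)>0$ such that all but $O(X^{\varepsilon})$ of the lattice point sets $P\subset[0,1)^d$ with $N=|P|\le X$ have the following property. For every symmetrization $S$ of $P$ and every $1\le p\le\infty$,
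\[ D_p(S)\ge c\,(\log N)^{d-3/2}\sqrt{\min\{p,\log N\}} . \]
The implied constant depends only on $d$ and $\varepsilon$.
\end{thm}

\noindent Consequently, for all but $O(X^{\varepsilon})$ integers $N\le X$, the estimate holds for \emph{every} lattice with $N$ points. This covers almost all integers and almost all primes. For such $N$, lattices miss the optimal $L^2$ discrepancy by a factor of at least $(\log N)^{(d-2)/2}$. The rationality of $L$ is essential, since suitable dilates and translates of lattices coming from totally real number fields do attain Roth's bound \cite{SK}.

For the star discrepancy $D_\infty$, Theorem \ref{maintheorem} gives the correct power of the logarithm.

\begin{thm}\label{startheorem} Let $d\ge3$ and $\varepsilon>0$. For all but $O(X^{\varepsilon})$ integers $N\le X$,
\[ (\log N)^{d-1}\ll\min_{|P|=N}D_\infty(P)\ll(\log N)^{d-1}\log\log N , \]
where the minimum is over lattice point sets in $[0,1)^d$. The implied constants depend only on $d$ and $\varepsilon$.
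\end{thm}

\noindent The upper bound is a theorem of Bykovskii \cite{BY}, and only the lower bound is new. In the plane, the lower bound holds for all point sets by a theorem of Schmidt \cite{SC}; see Shkredov \cite{SH} for recent upper bounds in that case. For $d\ge3$, nothing comparable is known for general point sets, cf.\ \cite{BLV}. Lower bounds of this strength were proved by Beck \cite{BE} for almost all Kronecker sequences, and by Levin \cite{LE} for the lattices of totally real fields. Neither result concerns the best choice of a generating vector.

Both theorems come from a study of the dual lattice
\[ \Lambda=\{h\in\Z^d\,:\,h\cdot x\in\Z\textrm{ for all }x\in P\} . \]
The map $P\mapsto\Lambda$ is a bijection between lattice point sets with $N$ points and subgroups of $\Z^d$ of index $N$. Set
\[ r(h)=\prod_{i=1}^d\max\{1,|h_i|\}\quad\textrm{and}\quad\rho(\Lambda)=\min_{h\in\Lambda\setminus\{0\}}r(h) . \]
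The number $\rho(\Lambda)\le N$ is the Zaremba index. An averaging argument gives a lattice with $\rho(\Lambda)\gg N/(\log N)^{d-1}$ for every $N$ \cite[Theorem 5.12]{NI}. In the plane, Zaremba's conjecture asserts that one logarithm can be saved in this bound. We show that in higher dimensions no more than one can be saved.

\begin{thm}\label{zarembatheorem} Let $d\ge3$ and $\varepsilon>0$. All but $O(X^{\varepsilon})$ of the subgroups $\Lambda\subset\Z^d$ of index $N\le X$ satisfy
\[ \rho(\Lambda)\ll\frac{N}{(\log N)^{d-2}} . \]
The implied constants depend only on $d$ and $\varepsilon$.
\end{thm}

\begin{remark} Our method needs a large family of lattices, and says nothing about an individual one. We are thus unable to remove the exceptional set. We also do not prove upper bounds matching Theorem \ref{maintheorem} for fixed $p$, or lower bounds matching Theorem \ref{zarembatheorem}, although we expect the exponents $d-3/2$ and $d-2$ to be the true ones.
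\end{remark}

The closest earlier result is the theorem of Einsiedler, Katok and Lindenstrauss \cite{EKL} that the exceptions to Littlewood's conjecture have Hausdorff dimension zero. That theorem gives no rate. For $d=3$, the single logarithm in Theorem \ref{zarembatheorem} corresponds to the threshold which Badziahin and Velani \cite{BV} conjectured for pairs of real numbers.

Our proof is modelled on the entropy methods of \cite{EK,EKL}. We must, however, work at a precision which is a power of $N$, and invariant measures cannot see such scales. In their place we use the Furstenberg set estimate of Ren and Wang \cite{RW}. The idea of gaining dimension in homogeneous dynamics through projection theorems is due to Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}; see also B\'enard and He \cite{BH}. The passage from dual vectors to discrepancy uses Riesz products in the manner of Hal\'asz \cite{HA}.

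In Section \ref{dualsection} we state three propositions and derive all theorems from them. Section \ref{typicalsection} contains a large deviation estimate for a random unimodular lattice. In Section \ref{familysection} we show that any large family of good rational lattices is spread out enough for this estimate to apply to it. From now on $d\ge3$ is fixed, all constants may depend on $d$, and vectors are measured in the maximum norm.

\section{Discrepancy via the dual lattice}\label{dualsection}

\subsection{The main estimates}

A set of vectors with nonzero coordinates will be called \emph{$K$-lacunary} if for any two distinct members $v,v'$ and \emph{every} $1\le i\le d$, one of $|v_i|,|v_i'|$ is at least $K$ times the other.

\begin{prop}\label{dualprop} For every $\varepsilon>0$ there exists $c>0$ such that all but $O(X^\varepsilon)$ of the subgroups $\Lambda\subset\Z^d$ of index $N\le X$ satisfy at least one of the following.
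\begin{enumerate}
\item[(i)] $\rho(\Lambda)\le N/(\log N)^{d-1}$.
\item[(ii)] $\Lambda$ contains a $3$-lacunary set of at least $c\log N$ vectors $h$ with $r(h)\le c^{-1}N/(\log N)^{d-2}$.
\end{enumerate}
\end{prop}

This will follow by comparing two estimates in the space $\mathcal X$ of unimodular lattices in $\R^d$. Let $\mu$ be the invariant probability measure on $\mathcal X$, and let $\mathcal X_Q$ be the set of lattices in $\mathcal X$ with no nonzero vector shorter than $1/Q$.

\begin{prop}\label{deviationprop} There exists $\kappa>0$ such that for all large $R$, the set $\mathcal B_R$ of all $y\in\mathcal X$ with the following two properties has $\mu(\mathcal B_R)\le e^{-\kappa R}$.
\begin{enumerate}
\item[(a)] We have $ay\in\mathcal X_{R^d}$ for every diagonal $a\in\mathrm{SL}_d(\R)$ with diagonal entries in $[e^{-R},e^R]$.
\item[(b)] There is no $8$-lacunary set of at least $\kappa R$ vectors $v\in y$ such that $e^{-R}\le|v_i|\le e^R$ for all $i$, and $|v_1\cdots v_d|\le R^{2-d}$.
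\end{enumerate}
\end{prop}

Let $\Delta=\{t\in[0,1]^d:\sum t_i=1\}$. Given $T$, put $a_t=\mathrm{diag}(e^{-t_1T},\dots,e^{-t_dT})$. If $\Lambda$ has index $N$ and $t\in\Delta$, then $y_{\Lambda,t}=(e^T/N)^{1/d}a_t\Lambda$ is unimodular. Finally, let
\[ \mathcal U_R=\left\{g\in\mathrm{SL}_d(\R)\,:\,|g_{ii}-1|\le\frac1{10d},\ \ |g_{ij}|\le\frac{e^{-2R}}{10d}\textrm{ for }i\ne j\right\} . \]

\begin{prop}\label{spreadprop} Let $\varepsilon>0$. For infinitely many integers $T$, let $\cE_T$ be a family of at least $e^{\varepsilon T}$ subgroups $\Lambda\subset\Z^d$, each of some index $N\in[e^T,e^{T+1})$ and with $\rho(\Lambda)>N/(\log N)^{d-1}$. Then for every $\eta>0$ there exist $\lambda>0$ and $t\in\Delta$ with $\min t_i\ge\lambda$, such that for infinitely many $T$,
\[ \mu\bigg(\bigcup_{\Lambda\in\cE_T}\mathcal U_R\,y_{\Lambda,t}\bigg)\ge e^{-\eta R},\qquad\textrm{where }R=\lambda T . \]
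\end{prop}

\noindent Propositions \ref{deviationprop} and \ref{spreadprop} are proved in Sections \ref{typicalsection} and \ref{familysection}, which are independent of each other.

\subsection{Proof of the theorems}

Theorem \ref{zarembatheorem} is immediate from Proposition \ref{dualprop}. The lower bound in Theorem \ref{startheorem} is the case $p=\infty$ of Theorem \ref{maintheorem}.

\begin{proof}[Proof of Theorem \ref{maintheorem}] We may assume that $N$ is large, and that the dual lattice $\Lambda$ satisfies the conclusion of Proposition \ref{dualprop}. Write $D(x)=D(S,x)$ and $e(u)=e^{2\pi iu}$.

Suppose first that (i) holds. Choose $h\in\Lambda\setminus\{0\}$ with $r(h)=\rho(\Lambda)$, and let
\[ \Phi(x)=\prod_{j=1}^d(1-x_j)\prod_{\sigma\in\{\pm1\}^d}\sin^2\big(\pi(\sigma_1h_1x_1+\dots+\sigma_dh_dx_d)\big) . \]
This function vanishes on $S$ and on the faces $x_j=1$. Each of the linear forms is uniformly distributed mod $1$ on the unit cube, so $\int\Phi\gg1$. Moreover, $|\partial_1\cdots\partial_d\Phi|\ll r(h)$. Integration by parts gives
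\[ N\ll\bigg|\sum_{x\in S}\Phi(x)-|S|\int\Phi\bigg|=\bigg|\int D\cdot\partial_1\cdots\partial_d\Phi\bigg|\ll\rho(\Lambda)D_1(S) . \]
Hence $D_1(S)\gg(\log N)^{d-1}$, which suffices for all $p$.

Suppose now that (i) fails, so that (ii) holds. For $h\in\Z^d$ and $I\subseteq\{1,\dots,d\}$, let $h_I$ be obtained from $h$ by replacing the coordinates outside $I$ by zero. If all coordinates of $h$ are nonzero, then direct integration shows that
\[ \widehat D(h)=\frac{N}{(2\pi i)^dh_1\cdots h_d}\sum_{I\ne\emptyset}(-1)^{d-|I|}\,|\{\sigma\in\Sigma\,:\,\sigma h_I\in\Lambda\}| , \]
where $\sigma$ acts coordinatewise. In particular, $|\widehat D(h)|\ll N/r(h)$.

In the lacunary set given by (ii), only $O(\log\log N)$ vectors have a coordinate of modulus at most $(\log N)^d$. Choose $q=\lceil(c/2)\log N\rceil$ of the others, and label them $h^1,\dots,h^q$ so that $|h_1^l|$ increases with $l$. For nonempty proper $I$ we have $r(h^l_I)\le N/(\log N)^d<\rho(\Lambda)$, so only the full set $I$ contributes to $\widehat D(h^l)$. Thus $|\widehat D(h^l)|\gg N/r(h^l)$. Put
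\[ W=\sum_{l=1}^q\frac N{r(h^l)}\ge\frac{c^2}2(\log N)^{d-1} . \]

Choose phases so that the functions $f_l(x)=2\cos(2\pi h^l\cdot x+\phi_l)$ satisfy $\int Df_l=2|\widehat D(h^l)|$. For complex $|\theta|\le1/2$, let $\Psi_\theta=\prod_{l=1}^q(1+\theta f_l)$. Consider a signed sum $h=\sum_{j\in A}\pm h^j$, where $A$ has least element $l$ and greatest element $l'$. Lacunarity gives $|h_i|\ge\frac12\max_{j\in A}|h_i^j|$ for all $i$. Hence $h$ has nonzero coordinates, and $r(h)\gg3^{l'-l}r(h^l)$. The total contribution of the terms with $|A|\ge2$ to $\int D\Psi_\theta$ is therefore
\[ \ll|\theta|^2\sum_{l<l'}\left(\frac{1+2|\theta|}3\right)^{l'-l}\frac N{r(h^l)}\ll|\theta|^2W . \]
It follows that with a small constant $\theta_0>0$,
\begin{equation}\label{riesz}
\left|\int D\cdot(\Psi_\theta-1)\right|\gg|\theta|W\qquad\textrm{for all }|\theta|\le\theta_0 .
\end{equation}

For $\theta=i\theta_0/\sqrt q$ we have $|\Psi_\theta|\le(1+4\theta_0^2/q)^{q/2}\ll1$. Thus $D_1(S)\gg W/\sqrt q$, which settles $1\le p\le2$.

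For $2\le p\le q$, take $\theta=\theta_0\sqrt{p/q}$. Then $\Psi_\theta\ge0$ and $\int\Psi_\theta=1$. The inequality $(1+\theta f_l)^2\le1+4\theta^2+2\theta f_l$ gives $\int\Psi_\theta^2\le(1+4\theta^2)^q$. By interpolation, $\|\Psi_\theta\|_{p/(p-1)}\le(1+4\theta^2)^{q/p}\ll1$, and \eqref{riesz} yields $D_p(S)\gg W\sqrt{p/q}$. For $p>q$ we use $D_p(S)\ge D_q(S)$.
\end{proof}

\subsection{Proof of Proposition \ref{dualprop}}

We first note that for $t\in\Delta$ and $h\in\Z^d\setminus\{0\}$,
\begin{equation}\label{shortvector}
|a_th|\le s\le1\quad\Longrightarrow\quad r(h)\le se^T .
\end{equation}
Indeed, $\max\{1,|h_i|\}\le e^{t_iT}$ for all $i$, and a nonzero coordinate gains the factor $s$.

Suppose that the proposition fails for some $\varepsilon$. Then there are a sequence of integers $T\to\infty$, numbers $c_T\to0$, and families $\cE_T$ as in Proposition \ref{spreadprop}, none of whose members satisfies (ii) with $c=c_T$. Apply that proposition with $\eta=\kappa/2$. We claim that for large $T$, every lattice $y=gy_{\Lambda,t}$ with $\Lambda\in\cE_T$ and $g\in\mathcal U_R$ lies in $\mathcal B_R$. This will contradict Proposition \ref{deviationprop}.

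If $a$ is diagonal with diagonal entries of modulus in $[e^{-R},e^R]$, then $aga^{-1}-1$ has operator norm at most $1/10$. If $a$ is also positive and unimodular, then $aa_t=a_{t'}$ with $t'\in\Delta$, because $\min t_i\ge\lambda$. By \eqref{shortvector}, the nonzero vectors of $ay=(aga^{-1})y_{\Lambda,t'}$ have length $\gg T^{1-d}$. This proves (a).

Next, let $v\in y$ be a vector as in (b), and let $v'=g^{-1}v$. Taking $a=\mathrm{diag}(1/v_i)$ shows that $|v_i'/v_i-1|\le1/9$ for all $i$. The vector $h\in\Lambda$ corresponding to $v'\in y_{\Lambda,t}$ therefore has nonzero coordinates, and
\[ r(h)=N|v_1'\cdots v_d'|\le2^dN(\lambda T)^{2-d} . \]
An $8$-lacunary set of $\kappa\lambda T$ such vectors $v$ would give a $3$-lacunary set of vectors $h$. Then (ii) would hold with a constant independent of $T$, which is impossible for large $T$. This proves (b). \qed

\section{Typical unimodular lattices}\label{typicalsection}

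Throughout this section, $n=d-1\ge2$. We will encode a random lattice by $n$ independent strings of digits. There are about $R^n$ places where a vector as in Proposition \ref{deviationprop} (b) can appear, but only about $R$ random bits, so these events are far from independent. The first two lemmas serve as a substitute for independence.

\subsection{Random grids}

Let $\Omega$ be a finite set with the uniform probability measure. The cut norm of $F:\Omega^n\to\R$ is
\[ \|F\|_\square=\sup|\E(Fb_1\cdots b_n)| , \]
where $b_j$ runs over the functions $\Omega^n\to[-1,1]$ which do not depend on the $j$th variable. We use the same definition on $[0,1]^n$. A \emph{random $m$-grid} is obtained by drawing $m$ elements of $\Omega$ for each of the $n$ coordinates, all independently, and forming the $m^n$ combinations.

\begin{lem}\label{gridlemma} Let $n\ge2$, $A\ge1$ and $0<\beta\le1/2$. There exists $c>0$ such that the following holds for all large $m$, uniformly in $\Omega$. If $f:\Omega^n\to\R$ satisfies
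\[ 0\le f\le M:=\frac{Am^{n-1}}{\log m}\quad\textrm{and}\quad\|f-1\|_\square\le m^{-\beta} , \]
then $f$ vanishes on a random $m$-grid with probability at most $m^{-cm}$.
\end{lem}

\begin{proof} We reveal the $m$ values $z$ of the last coordinate one at a time, somewhat as in the method of Kleitman and Winston \cite{KW}. Write $f_z=f(\cdot,z)$. In this proof, $|\cdot|$ denotes the measure of a set.

Let $n=2$, and let $U\subseteq\Omega$ be the set on which all previously revealed $f_z$ vanish. Call the next value $z$ bad if $|U|\ge m^{-\beta/2}$ and $\E(f_z1_U)<|U|/2$. The bound on the cut norm shows that this has conditional probability at most $2m^{-\beta/2}$. If $|U|\ge m^{-\beta/2}$ and $z$ is not bad, then $|U|$ is multiplied by at most $1-1/(2M)$. Hence, outside an event of probability $2^m(2m^{-\beta/2})^{m/2}$, the final set satisfies
\[ |U|\le\max\{m^{-\beta/2},e^{-m/(4M)}\}=\max\{m^{-\beta/2},m^{-1/(4A)}\} . \]
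All $m$ values of the first coordinate must fall in $U$, and the claim follows.

For $n\ge3$ we use induction. We build a function $G$ on $\Omega^{n-1}$, starting from $G=0$. At each step let $U=\{G>M\}$, and call the next value $z$ good if
\[ \|f_z-1\|_\square\le m^{-\beta/2}\quad\textrm{and}\quad\E(f_z1_U)\le m^{-\beta/2} . \]
If $z$ is good, add $f_z(1-1_U)$ to $G$. At all times $G\le2M$ and $\E G\le2m$, so $|U|\le2m/M\le m^{-\beta}$.

By the definition of the cut norm, the mean over $z$ of $\|f_z-1\|_\square$ is at most $m^{-\beta}$, and the mean of $\E(f_z1_U)$ is at most $|U|+m^{-\beta}$. Thus each step is good with conditional probability at least $1-3m^{-\beta/2}$. Outside an event of probability $2^m(3m^{-\beta/2})^{m/2}$, there are $m'\ge m/2$ good steps. The function $f'=G/m'$ then satisfies
\[ 0\le f'\le\frac{4Am^{n-2}}{\log m}\quad\textrm{and}\quad\|f'-1\|_\square\le2m^{-\beta/2}\le m^{-\beta/3} . \]
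If $f$ vanishes on the grid, then $f'$ vanishes on the grid formed by the first $n-1$ coordinates. The inductive hypothesis finishes the proof.
\end{proof}

Now let $\xi_{j,i}$ ($1\le j\le n$, $1\le i\le m$) be independent and uniform on $\Omega$. Given $I=(i_1,\dots,i_n)$, we call the variables $\xi_{j,i}$ with $i<i_j$ the \emph{past} of $I$, and the vector $(\xi_{1,i_1},\dots,\xi_{n,i_n})$ its \emph{present}.

\begin{lem}\label{decouplinglemma} Let $\mathcal I\subseteq\{1,\dots,m\}^n$ have at least $\theta m^n$ elements, where $0<\theta\le1$. For each $I\in\mathcal I$, let $A_I$ be an event determined by the past and the present of $I$. Assume that for each $I\in\mathcal I$ and each fixed past, the probability that $A_I$ holds for all presents in a random $m$-grid is at most $p$. Then
\[ \Pr\bigg(\bigcap_{I\in\mathcal I}A_I\bigg)\le(2m)^np^{c} \]
with a constant $c=c(n,\theta)>0$.
\end{lem}

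\begin{proof} We prove a more general claim by induction on $n$: the events may also depend on an independent random variable $Y$, and the probability in the assumption is taken over $Y$ as well. The case $n=0$ is trivial.

Call $i$ rich if at least $\theta m^{n-1}/2$ elements of $\mathcal I$ have first coordinate $i$. There are at least $\theta m/2$ rich values. For rich $i$, let $B_i$ be the intersection of the events $A_I$ with $i_1=i$. Let $s_i$ be the conditional probability of $B_i$ given $Y$, all $\xi_{j,i'}$ with $j\ge2$, and $\xi_{1,1},\dots,\xi_{1,i-1}$.

Fix $\xi_{1,1},\dots,\xi_{1,i-1}$. The mean of $s_i^m$ is then the probability that $B_i$ holds for $m$ independent copies of $\xi_{1,i}$. After adjoining these copies to $Y$, the inductive hypothesis applies to the remaining $n-1$ coordinates, and gives
\[ \E s_i^m\le p':=(2m)^{n-1}p^{c(n-1,\theta/2)} . \]
We may assume $0<p'\le1$. With $s=(p')^{1/(2m)}$, Markov's inequality gives $\Pr(s_i>s)\le\sqrt{p'}$. By successive conditioning, the probability that $B_i$ holds and $s_i\le s$ for all rich $i$ is at most $s^{\theta m/2}$. The probability to be estimated is thus at most $m\sqrt{p'}+(p')^{\theta/4}\le2m(p')^{\theta/4}$.
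\end{proof}

\subsection{Expanding horospheres}

For $\tau,\alpha\in\R^n$, let $\bar\tau=(\tau_1+\dots+\tau_n)/d$, and define
\[ a(\tau)=\mathrm{diag}(2^{\bar\tau-\tau_1},\dots,2^{\bar\tau-\tau_n},2^{\bar\tau}),\qquad u(\alpha)v=\Big(v_1,\dots,v_n,v_d+\sum_{j=1}^n\alpha_jv_j\Big) . \]
Both lie in $\mathrm{SL}_d(\R)$, and $a(\tau)u(\alpha)a(\tau)^{-1}=u(2^{\tau_1}\alpha_1,\dots,2^{\tau_n}\alpha_n)$. Put $\one=(1,\dots,1)$.

A smooth function $\psi:\mathcal X\to[0,1]$ is \emph{$Q$-tame} if it is supported in $\mathcal X_Q$, and its derivatives of order $k$ along a fixed basis of the Lie algebra are $O_k(Q^k)$. We need two known estimates for such functions. In both, $C>0$ and $0<\gamma<1$ are constants. First, for all $y\in\mathcal X_Q$ and $s\ge0$,
\begin{equation}\label{horosphere}
\int_{[0,1]^n}\psi(a(s\one)u(\beta)y)\,\mathrm d\beta=\int\psi\,\mathrm d\mu+O(Q^C2^{-\gamma s}) .
\end{equation}
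This is due to Kleinbock and Margulis \cite[Theorem 2.3 and Proposition 3.5]{KM}. To obtain this form, approximate the indicator of the cube by a sum of smooth bumps whose radius is a small power of $2^{-s}$. The proof in \cite{KM} shows that their constant is bounded by a Lipschitz and a Sobolev norm of $\psi$. Second, by the multiple mixing theorem of Bj\"orklund, Einsiedler and Gorodnik \cite{BEG}, for $2\le k\le2^n$ and $g_1,\dots,g_k\in\mathrm{SL}_d(\R)$,
\begin{equation}\label{mixing}
\int\prod_{i=1}^k\psi(g_iy)\,\mathrm d\mu(y)=\left(\int\psi\,\mathrm d\mu\right)^k+O\Big(Q^C\max_{i\ne j}\|g_ig_j^{-1}\|^{-\gamma}\Big) .
\end{equation}

\begin{lem}\label{cutlemma} There is a constant $C_1$ such that the following holds for large $Q$. If $\psi$ is $Q$-tame, $y\in\mathcal X_Q$ and $2^s\ge Q^{C_1}$, then the function $G(\beta)=\psi(a(s\one)u(\beta)y)-\int\psi\,\mathrm d\mu$ on $[0,1]^n$ has $\|G\|_\square\le1/Q$.
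\end{lem}

\begin{proof} Let $F=\psi-\int\psi\,\mathrm d\mu$ and $1\le H\le2^s$. The function $G$ is defined on all of $\R^n$, and we extend the test functions $b_j$ periodically. In $\int Gb_1\cdots b_n$, replace $\beta$ by $\beta+2^{-s}z$ and average over $z\in[0,H]^n$. The error is $O(H2^{-s})$. Applying the Cauchy--Schwarz inequality once in each coordinate of $z$ removes the functions $b_j$. Together with H\"older's inequality in $\beta$, this gives
\[ \|G\|_\square\le\bigg(\E_{z^0,z^1}\int_{[0,1]^n}\prod_{\omega\in\{0,1\}^n}F\big(u(z^\omega)a(s\one)u(\beta)y\big)\,\mathrm d\beta\bigg)^{1/2^n}+O(H2^{-s}) . \]
Here $z^0,z^1$ are independent and uniform on $[0,H]^n$, and $z^\omega=(z_1^{\omega_1},\dots,z_n^{\omega_n})$.

Expand the product in terms of $\psi$. Each nonconstant term is a multiple of a $(QH)^{O(1)}$-tame function. By \eqref{horosphere}, the integral can thus be replaced by one with respect to $\mu$, with error $(QH)^{O(1)}2^{-\gamma s}$. In the new integral the main terms from \eqref{mixing} cancel, leaving $O(Q^C(1+\min_j|z_j^0-z_j^1|)^{-\gamma})$. The mean of this is $O(Q^CH^{-\gamma})$. It remains to take $H$ to be a large power of $Q$, and then $C_1$ large.
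\end{proof}

\subsection{Proof of Proposition \ref{deviationprop}}

Let $\zeta=2^{-d}R^{2-d}$ and $V=[1,2]^n\times[\zeta,2\zeta]$. A point $\tau\in\Z^n\cap[0,R]^n$ is a \emph{hit} of $y\in\mathcal X$ if $a(\tau)y$ meets $V$. We first show that there is a constant $\kappa_0>0$ with the following property. For every $x\in\mathcal X$ and every set $Z$ of at most $\kappa_0R^n$ integer points, a uniformly random $\alpha\in[0,1]^n$ satisfies
\begin{equation}\label{avoid}
\Pr\big(u(\alpha)x\textrm{ has property (a), and all its hits lie in }Z\big)\le e^{-\kappa_0R} .
\end{equation}

Set
\[ L=\lceil\log_2R\rceil,\quad Q=R^{2d},\quad s=\lceil(C_1+3)\log_2Q\rceil,\quad b=2^{2s},\quad m=\lfloor R/(2s)\rfloor . \]
Then $s\asymp L\asymp\log m$ and $m\log m\asymp R$. For $I\in\{1,\dots,m\}^n$, let $\tau_I=2s(I-\one)$ and
\[ J_I=\{\tau\in\{0,\dots,L-1\}^n\,:\,\tau_I+s\one+\tau\notin Z\} . \]
If $\kappa_0$ is small, then $|J_I|\ge L^n/2$ for at least half of all $I$. Let $\mathcal I$ be the set of these, and fix $I\in\mathcal I$.

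Let $V'=[1.2,1.8]^n\times[1.2\zeta,1.8\zeta]$. The boxes $a(\tau)^{-1}V'$, $\tau\in J_I$, have bounded overlap, so their union $U$ has volume
\[ \mathrm{vol}(U)\asymp\zeta L^n\asymp m^{1-n}\log m . \]
By the formulas of Siegel and Rogers \cite{RG}, the number of points of a $\mu$-random lattice in $U$ has mean $\mathrm{vol}(U)$ and second moment $\mathrm{vol}(U)^2+O(\mathrm{vol}(U))$. Also, $\mu(\mathcal X\setminus\mathcal X_{R^d})\ll R^{-d^2}$. By the Cauchy--Schwarz inequality, the set of lattices in $\mathcal X_{R^d}$ which meet $U$ has measure $\gg m^{1-n}\log m$.

Convolve the indicator of this set with a smooth bump of mass $1$ supported in $\{\|g-1\|\le1/Q\}$. We obtain a $Q$-tame function $\psi$ with $\int\psi\,\mathrm d\mu\gg m^{1-n}\log m$. For $\tau\in J_I$, conjugation by $a(\tau)$ expands by $O(R)$, and $R/Q=o(\zeta)$. Therefore
\begin{equation}\label{robusthit}
\psi(y)>0,\ \|g-1\|\le1/Q\quad\Longrightarrow\quad a(\tau)gy\textrm{ meets }V\textrm{ for some }\tau\in J_I .
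\end{equation}

Write $\alpha_j=\sum_{i\ge1}\xi_{j,i}b^{-i}$ with digits in $\Omega=\{0,\dots,b-1\}$. Let $\alpha^-$ be the part of $\alpha$ formed by the past of $I$, and let $\xi$ be the present of $I$. Then
\[ a(\tau_I)u(\alpha)x=u(\beta)y,\quad\textrm{where }y=a(\tau_I)u(\alpha^-)x\textrm{ and }\beta\in\xi/b+[0,1/b]^n . \]
The lattice $y$ depends only on the past. Define $f:\Omega^n\to[0,\infty)$ by
\[ f(\xi)=\psi(a(s\one)u(\xi/b)y)\Big/\int\psi\,\mathrm d\mu , \]
and let $A_I$ be the event that $y\in\mathcal X_Q$ and $f(\xi)=0$.

The event in \eqref{avoid} implies $A_I$. Indeed, property (a) gives $y\in\mathcal X_Q$. The lattices $a(s\one)u(\beta)y$ and $a(s\one)u(\xi/b)y$ differ by an element within $O(2^{-s})=O(Q^{-3})$ of the identity. If $f(\xi)>0$, then \eqref{robusthit} produces a hit outside $Z$.

For any past with $y\in\mathcal X_Q$ we have $f\ll m^{n-1}/\log m$. Replacing $\beta$ by $\xi/b$ changes the value of $\psi$ by $O(Q^{-2})$, so Lemma \ref{cutlemma} gives $\|f-1\|_\square\ll m^{n-1}/Q\le1/m$. By Lemma \ref{gridlemma}, the assumption of Lemma \ref{decouplinglemma} holds with $\theta=1/2$ and $p=m^{-cm}$. Since $m\log m\asymp R$, estimate \eqref{avoid} follows.

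Now let $y\in\mathcal B_R$. Write $a(\tau)^{-1}=\mathrm{diag}(2^{l_1(\tau)},\dots,2^{l_d(\tau)})$. Each of the linear forms $l_i$ has a nonzero coefficient of $\tau_1$, and $|l_i|\le R$ on $[0,R]^n$. Every hit $\tau$ provides a vector $v\in y\cap a(\tau)^{-1}V$, which satisfies $e^{-R}\le|v_i|\le e^R$ and $|v_1\cdots v_d|\le R^{2-d}$.

Take a maximal family of hits such that any two of them satisfy $|l_i(\tau)-l_i(\tau')|\ge4$ for all $i$. The corresponding vectors are $8$-lacunary, so by (b) the family has fewer than $\kappa R$ members. Let $B_i$ be the set of values $\lfloor l_i(\tau)\rfloor$ on this family. By maximality, all hits lie in
\[ Z=\{\tau\in\Z^n\cap[0,R]^n\,:\,\mathrm{dist}(l_i(\tau),B_i)\le5\textrm{ for some }i\} . \]
Here $|Z|\ll\kappa R^n$, and there are $\exp(O(\kappa\log(1/\kappa)R))$ possibilities for $(B_1,\dots,B_d)$. For small $\kappa$, estimate \eqref{avoid} and the union bound give $\Pr(u(\alpha)x\in\mathcal B_R)\le e^{-\kappa R}$ for every $x$. Integrating over $x$ and using the invariance of $\mu$ completes the proof. \qed

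\section{Large families of rational lattices}\label{familysection}

In this section, $\cE=\cE_T$ is as in Proposition \ref{spreadprop}. We are free to pass to a subsequence of the values $T$, and to subfamilies of relative size $e^{-o(T)}$.

\subsection{An entropy function}

For nonempty $I\subseteq\{1,\dots,d\}$, let $k=|I|$ and $\Lambda_I=\Lambda\cap\Z^I$, and let $N_I$ be the index of $\Lambda_I$ in $\Z^I$. Let $\Delta_I$ be the face of $\Delta$ on which the coordinates outside $I$ vanish. For all $\Lambda\in\cE$,
\begin{equation}\label{goodlattice}
r(h)\ge e^TT^{-d}\quad(h\in\Lambda\setminus\{0\})\qquad\textrm{and}\qquad e^TT^{-d}\le N_I\le e^{T+1} .
\end{equation}
The second claim holds because $N_{\{i\}}\le N_I\le N$ for $i\in I$, and $N_{\{i\}}e_i\in\Lambda$. Here $e_i$ is the $i$th unit vector. By \eqref{shortvector}, \eqref{goodlattice} and Minkowski's second theorem, for each $t\in\Delta_I$ the lattice $a_t\Lambda_I\subset\R^I$ has a basis matrix which, together with its inverse, has norm at most $T^{C_2}$. We fix a radius $\nu=T^{-C_3}$ with a sufficiently large constant $C_3$.

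Let $k\ge2$. A \emph{shape} is a real array $w=(w_{ij})_{i,j\in I}$ such that $w_{ii}=0$ and $w_{il}\le w_{ij}+w_{jl}$. Shapes are ordered entrywise. They form a convex cone which is closed under the entrywise maximum $w\vee w'$. For vectors $t,t'$ we define the shapes
\[ [t]_{ij}=t_j-t_i\qquad\textrm{and}\qquad[t,t']=[t]\vee[t'] . \]
Every shape gives a submultiplicative norm on $k\times k$ matrices, and corresponding neighborhoods of the identity:
\[ \|g\|_w=k\max_{i,j}|g_{ij}|e^{w_{ij}T},\qquad G_w(s)=\{g\,:\,\|g-1\|_w\le s\} . \]
Note that $\|g\|_{[t]}$ is $k$ times the largest modulus of an entry of $a_tga_t^{-1}$. We have $G_w(s)G_w(s')\subseteq G_w(s+s'+ss')$, and $G_w(s)^{-1}\subseteq G_w(2s)$ for $s\le1/2$. For $s\le3/4$, the Haar measure of $G_w(s)$ in $\mathrm{GL}_k(\R)$ is $\asymp s^{k^2}\exp(-T\sum w_{ij})$. The bound on the basis matrix shows that
\begin{equation}\label{injective}
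g\mapsto g\Lambda_I\textrm{ is injective on }G_{[t]}(10\nu)\qquad(t\in\Delta_I,\ \Lambda\in\cE) .
\end{equation}
For $\Lambda\in\cE$, define the ball
\[ B_w(\Lambda,s)=\{\Lambda'\in\cE\,:\,\Lambda'_I\in G_w(s)\Lambda_I\} . \]

Choose a maximal set of centers $\Lambda\in\cE$ for which the sets $G_w(\nu/20)\Lambda_I$ are disjoint. Assign each member of $\cE$ to a center whose set meets its own. This partitions $\cE$ into \emph{$w$-cells}, and each cell lies in the ball of radius $\nu$ about any of its members. If $w\le w'$, then
\begin{equation}\label{cellcount}
B_w(\Lambda,1/2)\textrm{ meets at most }T^{O(1)}\exp\Big(T\sum(w'_{ij}-w_{ij})\Big)\textrm{ of the }w'\textrm{-cells.}
\end{equation}
Indeed, the centers of these cells are given by elements $g\in G_w(0.6)$, and the translates $G_{w'}(\nu/20)g$ are disjoint subsets of $G_w(3/4)$.

We next make the cells nearly equal in size. Enumerate the pairs $(I,w)$ with rational $w$, and consider the first $q=\lfloor\sqrt T\rfloor$ partitions. As $|\cE|\le e^{O(T)}$, there is a subfamily of relative size $\theta=e^{-o(T)}$ whose members all lie, for each $j\le q$, in cells of the $j$th partition with size in a single range $[s_j,2s_j)$. At most $|\cE|/s_j$ cells of the $j$th partition meet this subfamily. Repeatedly delete from it any such cell with fewer than $\theta s_j/(2q)$ remaining members. At most half of the subfamily is deleted.

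We rename what remains $\cE$, and restrict cells and balls to it. After passing to a subsequence of the values $T$, for each $I$ and each rational shape $w$ there is a number $H(w)=H_I(w)\ge0$ such that every nonempty $w$-cell has $|\cE|e^{-(H(w)+o(1))T}$ members. By \eqref{cellcount}, also
\begin{equation}\label{ballsize}
|B_w(\Lambda,s)|=|\cE|e^{-(H(w)+o(1))T}\qquad\textrm{uniformly in }\Lambda\in\cE\textrm{ and }\nu\le s\le1/2 .
\end{equation}

\begin{lem}\label{entropylemma} Each $H_I$ extends to a Lipschitz function on all shapes, with the following properties.
\begin{enumerate}
\item[(i)] If $w\le w'$, then $0\le H(w')-H(w)\le\sum(w'_{ij}-w_{ij})$.
\item[(ii)] $H([t])=0$ for all $t\in\Delta_I$.
\item[(iii)] If $w,w'\ge w''\ge[t]$ with some $t\in\Delta_I$, then $H(w\vee w')+H(w'')\le H(w)+H(w')$.
\item[(iv)] If $I\subset J$ and $t,t'\in\Delta_I$, then $H_J([t,t'])\ge H_I([t,t'])$.
\item[(v)] $H_{\{1,j\}}([e_1,e_j])>0$ for some $j\ne1$.
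\end{enumerate}
\end{lem}

\begin{proof} For rational shapes, (i) follows from \eqref{cellcount} and \eqref{ballsize}. Comparing two shapes with their maximum shows that $H$ is Lipschitz, so it extends by continuity. The conditions in (i)--(iv) define rational polyhedra, so it is enough to treat rational data.

\noindent\textbf{(ii)} Sort the basis matrices of the lattices $a_t\Lambda_I$ into cubes of side $T^{-C_2-1}$. This covers $\cE$ by $T^{O(1)}$ balls $B_{[t]}(\Lambda,1/2)$.

\noindent\textbf{(iii)} Fix a $w''$-cell. The $w$-cells which meet it lie in a single ball $B_{w''}(\Lambda,3\nu)$, so there are at most $e^{(H(w)-H(w'')+o(1))T}$ of them. The same holds for $w'$. By \eqref{injective}, the intersection of a $w$-cell and a $w'$-cell lies in a ball of shape $w\vee w'$ and radius $\nu$. Counting the members of the $w''$-cell gives the claim.

\noindent\textbf{(iv)} Let $\Lambda'_J=g\Lambda_J$ with $g\in G_{[t,t']}(\nu)$. The lattice $\Lambda_I$ has a basis of vectors $h$ with $|a_th|\le T^{C_2}$. For $l\in J\setminus I$ we have $t_l=0$, so $(gh)_l$ is an integer of size $O(\nu T^{C_2})$, and must vanish. Thus $g$ preserves $\R^I$ and maps $\Lambda_I$ onto $\Lambda'_I$. The ball for $J$ is therefore contained in the ball for $I$.

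\noindent\textbf{(v)} Let $I=\{1,j\}$ and $\Lambda'_I=g\Lambda_I$ with $g\in G_{[e_1,e_j]}(\nu)$. Then $g_{j1}N_{\{1\}}$ and $g_{1j}N_{\{j\}}$ are integers of size $O(\nu)$, so $g$ is diagonal. The projections of $\Lambda_I$ to the two axes are generated by $N_I/N_{\{j\}}$ and $N_I/N_{\{1\}}$, which are at most $eT^d$. This forces $g=1$. Hence $\Lambda_I$ is constant on cells, and takes at most $e^{(H_I([e_1,e_j])+o(1))T}$ values.

By the same bound on the projections, the sum of the groups $\Lambda_{\{1,j\}}$, $2\le j\le d$, has index at most $N(eT^d)^{d-1}$ in $\Z^d$. It thus has index $T^{O(1)}$ in $\Lambda$, and determines $\Lambda$ up to $T^{O(1)}$ possibilities. It follows that $\sum_jH_{\{1,j\}}([e_1,e_j])\ge\varepsilon$.
\end{proof}

The next lemma plays the role of the formula which expresses the entropy of a diagonal action as a sum over roots, cf.\ \cite{EK,EKL}.

\begin{lem}\label{linearlemma} For almost every $t_0\in\Delta_I$ there are numbers $\chi_{ij}\in[0,1]$, $i\ne j$, such that as $\lambda\to0^+$,
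\[ H([t_0]+\lambda w)=\lambda\chi(w)+o(\lambda),\qquad\textrm{where }\chi(w)=\chi_{t_0}(w)=\sum_{i\ne j}\chi_{ij}w_{ij} , \]
uniformly on bounded sets of shapes $w$.
\end{lem}

\begin{proof} Call a shape strict if $w_{ac}<w_{ab}+w_{bc}$ whenever $b\notin\{a,c\}$. The strict shapes form the interior of the cone of shapes. Fix $i\ne j$, and for strict $w$ let $\Gamma(w)\in[0,1]$ be the upper right derivative of $H$ at $w$ with respect to $w_{ij}$. By Lemma \ref{entropylemma} (iii), for strict $w,w'$ and $t\in\Delta_I$,
\begin{equation}\label{antitone}
[t]\le w\le w',\ w_{ij}=w'_{ij}\quad\Longrightarrow\quad\Gamma(w')\le\Gamma(w) .
\end{equation}
Let $z$ be the strict shape with off-diagonal entries $z_{ab}=1+\frac12[e_i-e_j]_{ab}$. Then $z_{ij}=0$, and its other off-diagonal entries are at least $1/2$. By \eqref{antitone}, the Borel functions $g_m(t)=\Gamma([t]+z/m)$ increase to a limit $g(t)$ as $m\to\infty$. Let $t_0$ be an interior point of $\Delta_I$ which is a Lebesgue point of $g$ and of all $g_m$, and put $\chi_{ij}=g(t_0)$.

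For strict $w$, let $F(w)$ be the set of all $v\in\R^I$ with coordinate sum zero such that $[v]_{ij}=w_{ij}$, and $[v]_{ab}<w_{ab}$ for all other pairs $a\ne b$. This set is nonempty. Indeed, slightly decreasing the off-diagonal entries other than $w_{ij}$ leaves a shape $\tilde w$, and we can take $v_a=\tilde w_{ia}+\mathrm{const}$. For fixed $m$, bounded $w$ and small $\lambda$, two applications of \eqref{antitone} give
\[ g_m(t_0+\lambda v)\le\Gamma([t_0]+\lambda w)\le g(t_0+\lambda v)\qquad\textrm{for all }v\in F(w) . \]
Let $w$ range over a small box in the cone of strict shapes. The sets $F(w)$ then contain the parallel cross-sections $[v]_{ij}=w_{ij}$ of a fixed open cylinder. Averaging over these and using the Lebesgue point property, we find that the mean of $|\Gamma([t_0]+\lambda w)-\chi_{ij}|$ over the box is at most $g(t_0)-g_m(t_0)+o(1)$. Since $m$ is arbitrary, this mean tends to zero.

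For almost every $t_0$ this holds for all pairs $(i,j)$. The functions $w\mapsto H([t_0]+\lambda w)/\lambda$ are uniformly Lipschitz and vanish at $w=0$. Their partial derivatives converge to the constants $\chi_{ij}$, locally in $L^1$ on the interior of the cone. Hence every locally uniform limit of these functions equals $\chi$, and the claim follows from the Arzel\`a--Ascoli theorem.
\end{proof}

Interior points of $\Delta_I$ at which the conclusion of Lemma \ref{linearlemma} holds will be called \emph{regular}. At such a point, Lemma \ref{entropylemma} (ii) gives $\chi([v])=0$ for all $v$, that is,
\begin{equation}\label{balanced}
\sum_{j\ne i}\chi_{ij}=\sum_{j\ne i}\chi_{ji}\qquad\textrm{for all }i\in I .
\end{equation}

\subsection{Rigidity at regular points}\label{rigiditysection}

We will use the following local setting. Let a regular point $t_0$, a number $\eta>0$ and finitely many rational shapes $w$ be given. Choose a small rational $\lambda>0$ and a rational $t\in\Delta_I$ with $|t-t_0|\le\lambda^2$, and put $\delta=e^{-\lambda T}$. We replace each $\Lambda_I$ by $a_t\Lambda_I$, and conjugate all matrices accordingly. The neighborhoods of shape $[t]+\lambda w$ then become
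\[ G^*_w(s)=\{g\,:\,k|(g-1)_{ij}|\le s\delta^{w_{ij}}\textrm{ for all }i,j\} . \]
The corresponding cells and balls will be called local $w$-cells and local $w$-balls. By \eqref{ballsize} and Lemma \ref{linearlemma}, if $\lambda$ is small and $T$ is large, then every nonempty local $w$-cell $B$, and every local $w$-ball $B$ of radius between $\nu$ and $1/2$, satisfies
\begin{equation}\label{localsize}
|\cE|\delta^{\chi(w)+\eta}\le|B|\le|\cE|\delta^{\chi(w)-\eta} .
\end{equation}

We also need the following result. A nonempty family of $\delta$-squares of the plane grid is a $(\delta,\sigma,K)$-set if for $\delta\le s\le1$, every disc of radius $s$ meets a proportion at most $Ks^\sigma$ of them. A $\delta$-tube is the union of the lines whose slope and intercept lie in a given $\delta$-square, with slopes in $[-1,1]$. We identify the tube with that square.

\medskip

\noindent\textbf{Furstenberg set estimate} (Ren--Wang \cite[Theorem 4.1]{RW})\textbf{.} \textit{Let $0<\sigma\le1$, $0<\tau\le2$ and $\eta_1>0$. There exists $\eta_2>0$ such that the following holds for small dyadic $\delta$. Suppose that each member of a $(\delta,\tau,\delta^{-\eta_2})$-set of squares in $[0,1]^2$ meets all members of some $(\delta,\sigma,\delta^{-\eta_2})$-set of tubes. Then the total number of tubes is at least}
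\[ \delta^{-\sigma-\min\{\tau,(\sigma+\tau)/2,1\}+\eta_1} . \]

\noindent In \cite{RW} the families of tubes have comparable sizes, which can be arranged by pigeonholing. Rounding $\delta$ to a power of $2$, translating the squares, or moving tubes by $O(\delta)$ affects only constant factors.

\begin{lem}\label{sumproductlemma} Let $i,j,l\in I$ be distinct. If $\chi_{ij}>0$ and $\chi_{jl}>0$ at a regular point, then
\[ \chi_{il}\ge\min\{\chi_{ij}+\chi_{jl},1\} . \]
\end{lem}

\begin{proof} Label the elements of $I$ so that $(i,j,l)=(1,2,3)$. For $a,b\in[0,1]$, let $w(a,b)$ be the shape with
\[ w_{12}=a,\quad w_{23}=b,\quad w_{13}=\max\{a,b\},\quad w_{21}=w_{32}=w_{31}=0 , \]
and with all other off-diagonal entries equal to $1$. Put
\[ \varphi(a,b)=\chi(w(a,b))-\chi(w(0,0))=a\chi_{12}+b\chi_{23}+\max\{a,b\}\chi_{13} . \]
Let $1/\eta$ be a large integer. We use the local setting for the shapes $w(a,b)$ with $a,b\in\eta\Z\cap[0,1]$.

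Let $\mathcal F$ be a local $w(0,0)$-ball of radius $\nu$. By \eqref{injective}, each of its members is obtained from the center by a unique $g\in G^*_{w(0,0)}(\nu)$. We associate with it the two points
\[ x=\left(\frac{g_{12}}{g_{11}},\frac{g_{13}}{g_{11}}\right)\qquad\textrm{and}\qquad\ell=\left(\frac{(g^{-1})_{13}}{(g^{-1})_{33}},\frac{(g^{-1})_{23}}{(g^{-1})_{33}}\right) . \]
The off-diagonal entries of $g^{\pm1}$ outside the upper left $3\times3$ block are $O(\delta)$. Hence $(gg^{-1})_{13}=0$ gives
\begin{equation}\label{incidence}
x_2+\ell_2x_1+\ell_1=O(\delta) .
\end{equation}
We regard $\ell$ as a line, which thus passes within $O(\delta)$ of $x$.

For two members of $\mathcal F$ with matrices $g,g'$, let $f=g'g^{-1}\in G^*_{w(0,0)}(4\nu)$. All these matrices are close to the identity. Comparing first rows in $g'=fg$, and third columns in $g^{-1}=(g')^{-1}f$, gives
\begin{equation}\label{distances}
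|f_{12}|+|f_{13}|+\delta\asymp|x-x'|+\delta,\qquad|f_{13}|+|f_{23}|+\delta\asymp|\ell-\ell'|+\delta .
\end{equation}
This has two consequences.

First, by \eqref{localsize}, at most $\delta^{-\varphi(1,0)-2\eta}$ local $w(1,0)$-cells meet $\mathcal F$. By \eqref{injective} and \eqref{distances}, $x$ varies by $O(\delta)$ on each of them. So the points $x$ occupy $O(\delta^{-\varphi(1,0)-2\eta})$ squares of side $\delta$. In the same way, the points $\ell$ occupy $O(\delta^{-\varphi(0,1)-2\eta})$ squares.

Second, consider the members of $\mathcal F$ for which $x$ lies in a given disc of radius $O(\delta^a)$, and $\ell$ in a given disc of radius $O(\delta^b)$. By \eqref{distances}, they lie in a single local $w(a',b')$-ball of radius $1/2$. Here $a'$ and $b'$ are $\max\{a-\eta,0\}$ and $\max\{b-\eta,0\}$, rounded down to multiples of $\eta$. Their proportion in $\mathcal F$ is therefore at most
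\begin{equation}\label{frostman}
\delta^{\varphi(a,b)-O(\eta)}\qquad(0\le a,b\le1) .
\end{equation}

Let $\tau=\chi_{12}+\chi_{13}$ and $\sigma=\chi_{23}$, so that $\varphi(a,0)=a\tau$ and $\varphi(1,b)=\tau+b\sigma$. Call a $\delta$-square heavy if it contains $x$ for a proportion at least $\delta^{\tau+3\eta}$ of $\mathcal F$. By the first consequence, the heavy squares account for at least half of $\mathcal F$. By \eqref{frostman} with $b=0$, there are at least $\delta^{-\tau+O(\eta)}$ of them, and a disc of radius $\delta^a$ meets at most $\delta^{a\tau-\tau-O(\eta)}$. They thus form a $(\delta,\tau,\delta^{-O(\eta)})$-set.

Condition on $x$ lying in a given heavy square. By \eqref{frostman} with $a=1$, the distribution of $\ell$ gives mass at most $\delta^{b\sigma-O(\eta)}$ to every disc of radius $O(\delta^b)$. Some family of $\delta$-squares whose masses agree within a factor of $2$ has total mass $\gg1/\log(1/\delta)$. This family is a $(\delta,\sigma,\delta^{-O(\eta)})$-set. By \eqref{incidence}, the corresponding tubes pass within $O(\delta)$ of the heavy square.

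Compare the Furstenberg set estimate with our upper bound for the number of squares occupied by $\ell$. Letting $\eta\to0$, we obtain
\[ \chi_{23}+\chi_{13}\ge\chi_{23}+\min\left\{\chi_{12}+\chi_{13},\frac{\chi_{12}+\chi_{13}+\chi_{23}}2,1\right\} . \]
Since $\chi_{12}>0$, the minimum is not attained by the first term, and the claim follows.
\end{proof}

\begin{lem}\label{closinglemma} Suppose that at a regular point, some $l\in I$ satisfies $\chi_{lj}=\chi_{jl}=0$ for all $j\ne l$. Then all $\chi_{ij}$ vanish.
\end{lem}

\begin{proof} Label the elements of $I$ so that $l=1$, and assume that $\beta=\chi_{ij}>0$ for some $i,j$. Let $M=k(5k+2)$. Let $w$ be the shape with $w_{1a}=w_{a1}=M$ for $a\ne1$, and with all other entries zero. Put $w'=w+[e_j-e_i]$. Then
\[ \chi(w)=\chi(w')=0\qquad\textrm{and}\qquad\chi(w\vee w')\ge2\beta . \]
We use the local setting for these three shapes, with $\eta=\beta/3$, and with $\lambda$ so small that $t_1\ge5k\lambda$.

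By \eqref{localsize}, some local $w$-cell and some local $w'$-cell have at least $|\cE|\delta^{2\eta}$ common members. Fix one of these, say $\Lambda$, and let $y=a_t\Lambda_I$. For every common member $\Lambda'$, choose $g\in G^*_w(\nu)$ and $g'\in G^*_{w'}(\nu)$ with $a_t\Lambda_I'=gy=g'y$. Then $\gamma=(g')^{-1}g$ is an automorphism of $y$.

If two members give the same $\gamma$, then their matrices satisfy $g_2g_1^{-1}=g_2'(g_1')^{-1}\in G^*_{w\vee w'}(4\nu)$. Each $\gamma$ therefore arises at most $|\cE|\delta^{2\beta-\eta}$ times, and we obtain at least $\delta^{-\beta}$ distinct automorphisms. They satisfy
\begin{equation}\label{gammasize}
\gamma_{ab}\ll\delta^{-2}\textrm{ for all }a,b,\qquad\gamma_{1b}\ll\delta^{M-2}\textrm{ for }b\ne1 .
\end{equation}

We claim that a matrix $A$ with $Ay\subseteq y$ must vanish if its entries are $O(\delta^{-4})$ and its first row is $O(\delta^{5k})$. Otherwise, applying $A$ to a suitable basis vector of $y$ gives a nonzero $h\in\Lambda_I$ with
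\[ |h_1|\ll T^{C_2}\delta^{5k}e^{t_1T}\qquad\textrm{and}\qquad|h_a|\ll T^{C_2}\delta^{-4}e^{t_aT}\quad(a\ne1) . \]
All these upper bounds are at least $1$, so $r(h)\le T^{O(1)}\delta^{k+4}e^T$. This contradicts \eqref{goodlattice}.

By \eqref{gammasize}, the first row of $\gamma\gamma'-\gamma'\gamma$ is $O(\delta^{M-4})$. The claim shows that our automorphisms commute, so they can be simultaneously triangularized over $\mathbb C$. They have determinant $\pm1$, so the principal logarithms of their diagonal entries are $O(T)$. There are exponentially many automorphisms, so by the pigeonhole principle we can find $\gamma\ne\gamma'$ whose corresponding diagonal entries have ratios $1+o(1)$.

The characteristic polynomial of $\gamma^{-1}\gamma'$ has integer coefficients, so these ratios equal $1$ for large $T$. Thus $A=\gamma-\gamma'$ is nilpotent. From \eqref{gammasize} we get
\[ 0=(A^k)_{11}=A_{11}^k+O(\delta^{M-2k}) , \]
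hence $A_{11}\ll\delta^{5k}$. The claim now gives $A=0$, a contradiction.
\end{proof}

At a regular point, write $i\sim j$ if $i=j$ or $\chi_{ij}>0$. This relation is transitive by Lemma \ref{sumproductlemma}. By \eqref{balanced}, every edge of the directed graph $\{(i,j):\chi_{ij}>0\}$ lies on a directed cycle, so $\sim$ is an equivalence relation. We will use two facts about it.
\begin{enumerate}
\item[(R1)] If some class has only one element, then $\chi=0$.
\item[(R2)] If $k\ge3$ and there is only one class, then $\chi_{ij}=1$ for all $i\ne j$.
\end{enumerate}
The first is Lemma \ref{closinglemma}. The second follows by applying Lemma \ref{sumproductlemma} to a pair $(i,l)$ for which $\chi_{il}$ is least.

\subsection{Proof of Proposition \ref{spreadprop}}

Call $I$ \emph{full} if $\Delta_I$ has a regular point at which all $\chi_{ij}=1$. We show that $\{1,\dots,d\}$ is full by climbing through the faces of $\Delta$.

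By Lemma \ref{entropylemma} (ii) and (iii), the function $H([t,t'])$ is subadditive when the segment from $t$ to $t'$ is subdivided. It is also Lipschitz. Fix $\lambda>0$ and a vector $v$ with coordinate sum zero. By Lemma \ref{linearlemma} and Fubini's theorem, for almost every $t$ such that $t$ and $t+\lambda v$ lie in the face under consideration,
\begin{equation}\label{lineintegral}
H([t,t+\lambda v])\le\int_0^\lambda\chi_{t+sv}([0,v])\,\mathrm ds .
\end{equation}

Take $j$ as in Lemma \ref{entropylemma} (v), and any three-element set $J\supset\{1,j\}$. By Lemma \ref{entropylemma} (iv) and continuity, $H_J([t,t'])>0$ for all $t,t'\in\Delta_J$ close to $e_1,e_j$. By \eqref{lineintegral}, we have $\chi\ne0$ at some regular point of $\Delta_J$. By (R1) no class there is a singleton, so there is only one class. By (R2), $J$ is full.

Now suppose that $I$ is full, $k=|I|\ge3$, and $J=I\cup\{l\}$ is not full. Let $\mathcal V$ be the set of vectors $e_a-e_b$ with distinct $a,b\in I$. At a regular point $t$ of $\Delta_J$, a direct count gives
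\[ \Theta(t):=\sum_{v\in\mathcal V}\chi_t([0,v])=(k-1)\bigg(2\sum_{i,j\in I,\ i\ne j}\chi_{ij}+\sum_{i\in I}(\chi_{il}+\chi_{li})\bigg) . \]
Put $\Theta_0=2k(k-1)^2$. By (R1) and (R2), either $\chi=0$, or the class of $l$ contains exactly $m$ elements of $I$, where $1\le m\le k-1$. In the latter case $\Theta(t)\le\Theta_0-(k-1)(4m(k-m)-2m)$. In both cases,
\begin{equation}\label{deficit}
\Theta(t)\le\Theta_0-2 .
\end{equation}

On the other hand, let $t_0\in\Delta_I$ be a regular point with all $\chi_{ij}=1$, and fix a small $\eta>0$. By Lemma \ref{linearlemma}, for small $\lambda$ and all $t$ in the ball of radius $\lambda$ about $t_0$ in $\Delta_I$,
\[ \sum_{v\in\mathcal V}H_I([t,t+\eta\lambda v])\ge(\Theta_0-1/2)\eta\lambda . \]
By Lemma \ref{entropylemma} (iv) and continuity, the same sum for $H_J$ is at least $(\Theta_0-1)\eta\lambda$ for all $t$ in a thin cylinder in $\Delta_J$ over this ball. The segments involved stay in the cylinder of the same height over the ball of radius $(1+\eta)\lambda$. Integrating \eqref{lineintegral} over the smaller cylinder and using \eqref{deficit} gives
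\[ \Theta_0-1\le(1+\eta)^{k-1}(\Theta_0-2) , \]
which is false for small $\eta$. Hence $J$ is full, and by induction so is $\{1,\dots,d\}$.

Finally, take a regular point of $\Delta$ with all $\chi_{ij}=1$. Use the local setting of Section \ref{rigiditysection}, with $\eta/2$ in place of $\eta$, for the shape $w$ whose off-diagonal entries all equal $2$. We may assume that $\min t_i\ge\lambda$. With $R=\lambda T$ we have $\delta=e^{-R}$, and
\[ \mathcal U:=G_w^*(1/100)\cap\mathrm{SL}_d(\R)\subseteq\mathcal U_R . \]
By \eqref{injective}, each of the sets $\mathcal Uy_{\Lambda,t}$ has measure at least $T^{-O(1)}\delta^{2d(d-1)}$.

If $\mathcal Uy_{\Lambda,t}$ meets $\mathcal Uy_{\Lambda',t}$, and the indices of $\Lambda$ and $\Lambda'$ agree within a factor of $1.01$, then $\Lambda'$ lies in the local $w$-ball of radius $1/2$ about $\Lambda$. The indices fall into $O(1)$ such ranges. By \eqref{localsize}, every point of $\mathcal X$ thus lies in $O(|\cE|\delta^{2d(d-1)-\eta/2})$ of the sets $\mathcal Uy_{\Lambda,t}$. For large $T$, their union therefore has measure at least
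\[ T^{-O(1)}\delta^{\eta/2}\ge e^{-\eta R} . \]
This proves Proposition \ref{spreadprop}. \qed

\end{document}
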